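# SOLENOIDS IN THE PARAMETER PLANE OF SIMPLE CIRCLE MAPS: A SET OF ZERO AREA

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that the infinitely renormalizable maps form a set of zero area in the non-invertible part of the standard sine family, and also in the real cubic family. No restriction is placed on the combinatorics. The main step is a distortion estimate for area in parameter space, which replaces the Koebe theorem used for maps with one critical point.

## 1. Introduction

Brucks, Ringland and Tresser [BRT] introduced the Farey web as a tool for understanding how two-parameter families of circle maps pass from simple to complicated dynamics. The web organizes the frequency-locking regions. Within these regions chaos sets in by period doubling [MT], at maps which are infinitely renormalizable. Such maps occur with uncountably many other combinatorial types throughout the non-invertible part of the parameter plane. They have solenoidal attractors, which are neither periodic nor chaotic. We show that, all together, they have zero area.

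For the quadratic family this is Lyubich's theorem [L], the last step in his proof that almost every quadratic map is regular or stochastic. It was extended to analytic unimodal families in [ALM, AM]. With two critical points, the density of hyperbolicity [KSS1, KSS2, RS] shows that the infinitely renormalizable parameters are nowhere dense. Smania [Sm] proved that those of *bounded* combinatorial type have measure zero, in the cubic family and in generic analytic families, and he asked about unbounded types. See also [W] for the renormalization horseshoe. As Smania points out, the unimodal argument depends on the conformality of holomorphic maps of one variable, which fails for two parameters. We give up control of the shape of parameter windows, and control only their area.

Section 2 contains the definitions and statements. Section 3 collects the known results that we use, and the proofs are in Section 4.

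## 2. Summary of Results

We consider the *standard sine family* above its critical line,
$$f_{a,b}(x)=x+a+\tfrac{b}{2\pi}\sin 2\pi x \pmod 1,\qquad b>1,$$
and the *cubic family*, consisting of the maps $\pm x^3+ax+b$ with two real critical points. In both cases $c_1,c_2$ denote the critical points, and $v_j=f(c_j)$.

A closed interval $J$ with a critical point in its interior is *restrictive*, of period $p$, if $J,f(J),\dots,f^{p-1}(J)$ have disjoint interiors, $f^p(J)\subset J$, and $f^p(\partial J)\subset\partial J$. The union of these $p$ intervals is its *cycle*. The map $f$ is *infinitely renormalizable* if it has restrictive intervals of arbitrarily large period. The intersection of a nested sequence of cycles with periods $p_n\to\infty$ is a *solenoid*. Bounded type means that the ratios $p_{n+1}/p_n$ of consecutive periods are bounded. We do not assume this.

**Theorem 1.** *The set of $(a,b)$ with $b>1$ for which $f_{a,b}$ is infinitely renormalizable has zero Lebesgue measure.*

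**Theorem 2.** *The infinitely renormalizable maps in the cubic family form a set of zero Lebesgue measure.*

By the classification of topological attractors [MS], Theorem 1 has the following consequence.

**Corollary 1.** *For almost every $b>1$ and almost every $a$, each point of a residual subset of the circle either converges under $f_{a,b}$ to a periodic orbit, or falls into a cycle of intervals on which $f_{a,b}$ is transitive.*

**Remark 1.** The multimodal form of the regular-or-stochastic conjecture (see [P, Sm]) requires both that solenoids have measure zero and that typical finitely renormalizable maps be regular or stochastic. We prove the first statement for these two families. We do not prove the second, and we do not treat more than two critical points.

Let $E$ be the set of maps, in either family, with a solenoid containing both critical points. The other solenoids are handled by the unimodal theory. Around each $f\in E$ we construct nested holomorphic charts $\psi_m$ of parameter space, one for each scale in phase space. Let $\mathcal D_m$ measure the distortion of the Jacobian of $\psi_m$. The logarithm of this Jacobian is pluriharmonic, and Harnack's inequality leads to
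$$\mathcal D_{m+1}\le \tfrac12\mathcal D_m+C\log \mathcal D_m,$$
unless $f$ has an almost parabolic orbit at scale $m$. In that case a definite proportion of nearby maps have a non-repelling cycle at that scale. No map has more than two such cycles, so for almost every $f$ this happens only finitely often. Hence $\mathcal D_m$ is bounded, and a density argument completes the proof.

The charts are in the spirit of Thurston's pullback and Epstein's deformation spaces. Their contraction (Lemma 4) adapts McMullen's use of univalent line fields and inflexibility [Mc1, Mc2].

## 3. Preparatory material on bimodal maps

We extend $f$ to $\mathbb C/\mathbb Z$ or $\mathbb C$, and write $z_t=f^t(z_0)$. An open interval $I$ is *nice* if the forward orbit of $\partial I$ misses $I$. Its *entry domains* are the components of $\bigcup_{t\ge1}f^{-t}(I)\cap\mathbb R$. The one containing $x$ is $L_x(I)$, and those contained in $I$ are *return domains*. We say $J$ is *$\delta$-well inside* $I$ if both components of $I\setminus J$ have length at least $\delta|J|$.

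**Fact 1** [MS]. The map $f$ has negative Schwarzian derivative on $\mathbb R$ and no wandering intervals. Each non-repelling real cycle attracts a critical point, so there are at most two. If $f\in E$, then all real cycles are repelling, pullbacks of short intervals are uniformly short, and the closure $P$ of the critical orbits is a minimal Cantor set containing $c_1$ and $c_2$.

A first entry map to a nice interval passes through each critical point at most once. By the Koebe principle, it therefore pulls intervals well inside $I$ back to intervals well inside the entry domain.

**Fact 2.** The map $f$ is a covering over the complement of $\{v_1,v_2\}\subset\mathbb R$. Thus inverse branches of $f^t$ are univalent on each half-plane, and a monotone real inverse branch on an interval $J$ extends univalently to $\mathbb C_J=(\mathbb C\setminus\mathbb R)\cup J$. By the Schwarz lemma, such a branch does not decrease the angle under which $J$ is seen from a non-real point.

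Let $f\in E$ and let $V$ be a neighborhood of the critical points. Along orbits avoiding $V$, $|Df^t(z_0)|$ grows exponentially, locally uniformly in $z_0$. Indeed, by minimality these orbits stay away from $P$, except for a bounded number of final steps. Away from $P$ the hyperbolic metric of its complement is strictly expanded, and near infinity the expansion is evident. It follows that the points which enter $V$ or, for a cubic, escape to infinity, are dense.

**Fact 3** [SV, Theorems A and C and the erratum]. Let $f\in E$. The following hold for small nice intervals, with constants depending on $f$.

(i) There is $\xi>0$ with the following property. Let $I_0\ni c_j$ be nice and let $I_{k+1}=L_{c_j}(I_k)$ be its *principal nest*. If the first return of $c_j$ to $I_{k-1}$ is not in $I_k$, then $I_{k+1}$ is $\xi$-well inside $I_k$.

(ii) If $J$ and $I$ are nice and $J$ is $\delta$-well inside $I$, then $L_x(J)$ is $\delta'$-well inside $L_x(I)$, where $\delta'=\delta'(\delta)>0$.

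**Fact 4** [Sh2, CST]. Let $f\in E$. Small restrictive intervals come in pairs $J_1\ni c_1$, $J_2\ni c_2$, with unimodal transition maps $G_1:J_1\to J_2$ and $G_2:J_2\to J_1$. The return map to each $J_j$ extends to a real polynomial-like map of degree four, with modulus bounded below. Its filled Julia set meets $\mathbb R$ in $J_j$.

Consequently [Mc1], after rescaling $J_1$ and $J_2$ to unit size, the pairs $(G_1,G_2)$ form a precompact family of holomorphic maps on fixed neighborhoods of these intervals. In particular the return map has an orientation-reversing fixed point at a definite distance from $c_j$ and from $\partial J_j$. The multiplier at its fixed endpoint is bounded away from $1$. This follows from the minimum principle applied to the limit maps, since the image of the adjacent lap contains $c_j$.

**Fact 5** [KSS1, Sh1, CST]. Suppose two real polynomials have only real critical points, all of even order and with bounded orbits, and have only repelling cycles. If they are topologically conjugate on $\mathbb R$, with corresponding critical points of equal order, then they are affinely conjugate.

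**Fact 6** [ALM, AM]. In a real-analytic one-parameter family of unimodal maps with negative Schwarzian and a quadratic critical point, which contains a hyperbolic map, the infinitely renormalizable parameters have measure zero. Hyperbolic maps are dense in both of our families [KSS1, RS].

**Fact 7** [GL]. For a Beltrami coefficient $\nu$ on the unit disk, extended by zero, let $h$ solve the Beltrami equation and let $\mathcal B(\nu)$ be its Schwarzian derivative on $|\zeta|>1$. Then $\mathcal B(\nu)=\mathcal B(\nu')$ exactly when $\nu'$ is the pullback of $\nu$ by a quasiconformal self-map of the disk which is the identity on the boundary. The map $\mathcal B$ is holomorphic, and
$$D\mathcal B(\nu)\xi\,(\zeta)=-\frac6\pi\,h'(\zeta)^2\int\frac{\xi(z)\,(\partial h(z))^2}{(h(z)-h(\zeta))^4}\,dA(z).$$
Put $\Pi=D\mathcal B(0)$. Then $\Pi\xi=0$ exactly when $\xi=\bar\partial e$ for a vector field $e$ vanishing outside the disk.

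Let $Y$ be the space of holomorphic functions on $|\zeta|>1$ with finite norm $\sup(|\zeta|-1)|\zeta|^3|\phi(\zeta)|$. By the Ahlfors–Weill formula, each $\phi\in Y$ is $\Pi\xi$ for some $\xi$ with $|\xi(z)|\le C\|\phi\|(1-|z|)$.

**Fact 8.** Let $\mathcal F$ be a bounded holomorphic map from the unit ball of a Banach space to a Banach space, with $\mathcal F(0)=0$ and $D\mathcal F(0)$ onto. The following hold, with constants depending only on the bound for $\mathcal F$ and on the constant of surjectivity.

(i) Each linear map $\mathbb C^2\to\ker D\mathcal F(0)$ of norm at most $1$ is the derivative at $0$ of a holomorphic map from a ball of definite radius into $\mathcal F^{-1}(0)$.

(ii) Each small zero $x_1$ of $\mathcal F$ lies on a holomorphic disk of zeros $x(\lambda)$, $|\lambda|<2$, with $x(0)=0$, $x(1)=x_1$ and $\|x(\lambda)\|\le C\|x_1\|$.

To see this, apply the Lyusternik–Graves theorem in the space of power series with absolutely summable coefficients. There $\mathcal F$ acts analytically near $0$, and $D\mathcal F(0)$ acts on each coefficient, so it is still onto. In (i) solve for the terms of order at least two. In (ii) write $x(\lambda)=\lambda x_1+\lambda(\lambda-1)y(\lambda)$ and solve for $y$. Real symmetry can be preserved in both cases.

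## 4. Proofs

Until Lemma 8 we fix $f\in E$. The constants $c,C$, and those implied by $\lesssim$ and $\asymp$, may depend on $f$ but not on the scale. All radii are small.

Near $c_j$ write $f=v_j\pm\zeta_j^2$, and measure distances there in the real conformal coordinate $\zeta_j$. Put $D_j(r)=\{|\zeta_j|<r\}$ and $I_j(r)=D_j(r)\cap\mathbb R$. Let $d(z)$ be the distance to the critical set. We write $(i,r)\to(j,r')$ if $f^t(I_i(r))\subset I_j(r')$ for some $t\ge1$.

### Scales

**Lemma 1.** *There is $\gamma\in(0,1)$ such that:*

*(i) for each $\sigma$, some $I_j(r)$ with $\sigma\le r\le C\sigma$ is nice;*

*(ii) if an iterate maps an interval $T$ into $I_j(r)$, and $\Lambda\ge1$, then an iterate maps the concentric interval $c\Lambda^\gamma T$ into $I_j(\Lambda r)$;*

*(iii) $(j,r)\not\to(j,r/C)$.*

*Proof.* (i) Let $I=I_j(r)$ be the smallest nice interval with $r\ge\sigma$, and suppose $r\gg\sigma$. Every point of $(\sigma,r)$ returns to $I$, so this interval lies in one return domain $U$. Let $R$ be the return map. We cannot have $|R(y)|=y$ at a point of $(\sigma,r)$, nor $|R(y)|>y$ throughout, since either would give a smaller nice interval. So $|R(y)|<y$ throughout.

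By Fact 1, $(\sigma,r/2)$ is then well inside $U$. This forces $c_j\in U$ and $U=I$. Thus $\bar I$ is restrictive and its interior fixed points all lie in the closure of $I_j(\sigma)$, contrary to Fact 4.

(ii) By (i), between $I_j(r)$ and $I_j(\Lambda r)$ there are at least $c\log\Lambda-C$ nested nice intervals, each well inside the next. Apply Fact 3(ii) to their entry domains containing $T$.

(iii) Otherwise a nice interval strictly between the two would be smaller than its own central return domain. □

Fix a small $\sigma_0$ and put
$$\varphi(\sigma)=\sup\{r:(2,r)\to(1,\sigma)\},\qquad \Sigma(s)=\sup_{s\le\sigma\le\sigma_0}\varphi(\sigma)\,(s/\sigma)^{1/\gamma}.$$
Lemma 1(ii) gives $\varphi(\sigma/\Lambda)\lesssim\Lambda^{-\gamma}\varphi(\sigma)$. Hence
$$\Lambda^{-1/\gamma}\Sigma(s)\le\Sigma(s/\Lambda)\lesssim\Lambda^{-\gamma}\Sigma(s).\tag{1}$$
Moreover, for large $C$,
$$(2,2\Sigma(s))\not\to(1,s),\qquad (1,s)\not\to(2,\Sigma(s)/C).\tag{2}$$
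The first statement is clear. If the second failed, take $\sigma$ nearly realizing the supremum. Lemma 1(ii) would give $(1,cC^\gamma\sigma)\to(2,\varphi(\sigma)/2)\to(1,\sigma)$, against Lemma 1(iii).

**Definition 1.** A pair of radii $(s_1,s_2)$ is *clean*, with margin $\eta$, if $(i,(1-10\eta)s_i)\not\to(j,(1+10\eta)s_j)$ for all $i,j$.

**Lemma 2.** *There is $\eta>0$ such that for every small $s$ there is a clean pair with $s_1\asymp s$ and $s_2\asymp\Sigma(s)$.*

*Proof.* Call a radius *good* at $c_j$ if it satisfies the condition with $i=j$.

First, there is a clean pair just outside each restrictive pair $J_1,J_2$. The endpoint multiplier is bounded away from $1$, so we can choose the radii so that each $G_j$ maps the smaller enlargement of $J_j$ beyond the larger enlargement of the other interval. The same is then true at all later passages through $J_1$ and $J_2$. At any other time the image of $J_j$ is an $f^p$-invariant interval outside $J_1\cup J_2$, so it cannot lie in the domain of either polynomial-like map. By (1) and (2), this pair has $s_2\asymp\Sigma(s_1)$.

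Next take a nice $I_0\ni c_j$ and its principal nest. Let $n\le\infty$ be the first index with $I_{n+1}$ $\xi$-well inside $I_n$. If $n=\infty$, let $I_n$ be the limit of the nest, a restrictive interval. By Fact 3(i), a single iterate $R$ maps $I_{k+1}$ into $I_k$, boundary to boundary, for all $k<n$. By Fact 1, $|R(x)-R(c_j)|\lesssim|x-c_j|^2/|I_0|$ on those $I_{k+1}$ for which $|I_k|\le|I_0|/2$. If $|I_n|\ll|I_0|$, this fails at an endpoint of an $I_{k+1}$ whose length is a large fixed multiple of $|I_n|$. So $|I_n|\asymp|I_0|$. In particular every range $[r,Cr]$ contains a good radius.

Apply this at $c_1$, with $I_0$ of radius at most $s$ and comparable to $s$. If $n=\infty$ we are done. Otherwise fix a large $M$.

Suppose $|I_{n+1}|\ge s/M$. Put $I=I_{n+1}$ and $B=L_{c_2}(I)$. By Fact 3(ii), the return domains of $I$ are well inside $I$. Choose $s_1$ with $I_1(s_1)$ well inside $I$ and all return domains well inside $I_1(s_1)$. An interval about $c_2$ which is mapped into $I_1((1+10\eta)s_1)$, or back into $B$, is well inside $B$ by Fact 1. So a suitable $s_2\asymp|B|$ gives a clean pair, and $|B|\lesssim\Sigma(s)$. If $|B|\ll\Sigma(s)$, replace $s_2$ by a good radius which is a small definite multiple of $\Sigma(s)$ and exceeds $2|B|$. The new pair is clean by (2).

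Suppose $|I_{n+1}|<s/M$. Then $s_1=4s/M$ is good. Let $r$ be the radius of $I_n$, and let $r_*=\max(\varphi(r),\Sigma(s_1/2)/C)$, with $C$ as in (2). Then $(1,s_1/2)\not\to(2,r_*)$, while $\varphi(2s_1)\lesssim M^{-\gamma}r_*$. For $M$ large, a good radius $s_2\le r_*/4$ comparable to $r_*$ gives a clean pair. □

A *level* is a set $V=D_1(s_1)\cup D_2(s_2)$ given by Lemma 2. We put
$$V^k=D_1((1+k\eta)s_1)\cup D_2((1+k\eta)s_2),\qquad |k|\le10.$$
The letter $s$ stands for the radius of whichever component is concerned. The *ratio* of two levels is the ratio of their radii $s_1$.

### Orbits avoiding a level

An orbit $z_0,\dots,z_t$ ending near $V$ has *radius* $r$ if the corresponding inverse branch of $f^t$ is univalent on $D(z_t,rs)$. The *scale* of the visit at time $t$ is $h=s/|Df^t(z_0)|$. If $t\ge1$, Koebe's theorem gives $h\lesssim d(z_0)/r$.

**Lemma 3.** *(i) There is $\varepsilon>0$ such that every orbit which ends in $V^9$, and avoids $V^{-9}$ before that, has radius $\varepsilon$. If it starts near $v_i$, its scale is $\lesssim|z_0-v_i|+s_i^2$.*

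*(ii) Let $h_1,h_2,\dots$ be the scales of successive visits of an orbit to $\{d\lesssim s\}$, each of radius $r$. Then*
$$\sum_{l<k}h_l^{-2}\lesssim r^{-2}h_k^{-2},\qquad \sum_l h_l\lesssim r^{-3}h_1 .$$

*(iii) Given $\theta>0$, if $V'\subset V$ are levels of large enough ratio, then for $z_0\in V^9$ the first visit to $V'$ has scale at most $\theta s$.*

*(iv) Let $V'\subset V$ have bounded ratio, and let $Z\subset V^9$. Let $n(z)$ count the visits of $z$ to $Z$ before it enters $V'^{-2}$. Suppose all these visits have radius $y\le\frac12$. If $Q$ is a square on which they have scale at most $R\cdot\operatorname{side}Q$, with $R\geq 2$, then*
$$\big|\{z\in Q:n(z)>y^{-C}(k+\log R)\}\big|\le2^{-k}|Q|.$$

*Proof.* (i) A pullback of $D(z_t,\varepsilon s)$ which misses $\mathbb R$ can be pulled back univalently forever. So take a real point $x_t$ in this disk, and the interval $J_t$ of radius $\eta s/2$ about it. While the pullbacks $J_l\ni x_l$ are real and monotone, the pullback of the disk lies within $C\varepsilon\operatorname{dist}(x_l,\partial J_l)$ of $x_l$.

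The only obstruction to continuing is that $J_l$ contains some $v_i$ and $z_{l-1}$ is near $c_i$. By cleanness, $J_l$ does not contain $f(I_i((1-10\eta)s_i))$. Hence $\operatorname{dist}(x_l,\partial J_l)\lesssim|x_l-v_i|+s_i^2$. As $z_{l-1}\notin V^{-9}$, the point $x_l$ must lie at distance $\gtrsim s_i^2$ from $v_i$, on the side not covered by the fold. So the disk lifts univalently, off the real line. The same estimate gives the bound on the scale.

(ii) Choose a point of the disk at the $k$-th visit whose imaginary part is $\gtrsim rs$, and pull it back. Let $g_l$ be the length, in the hyperbolic metric of the half-plane, of the pullback at the $l$-th visit of a vector of length $rs$ there. Then $g_k\lesssim1$.

At a point $z$ near $c_j$, the component of the preimage of a half-plane omits the point $\zeta_j=\pm i\,d(z)$. Comparing with the metric of a punctured half-plane, $f$ expands hyperbolic length at $z$ by at least $1+c(\operatorname{Im}z/d(z))^2$. It never contracts hyperbolic length. Therefore $(rh_k/h_l)^2\lesssim g_{l+1}^2-g_l^2$, and summing gives the first inequality. The partial sums of $h_l^{-2}$ thus grow by a factor $1+cr^2$ at each step, which gives the second.

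(iii) Insert $k$ levels $V^{(i)}$ between $V$ and $V'$, with successive ratios large in terms of $\theta$. Suppose the scale exceeds $\theta s$. The first visit to $V^{(i)}$ has scale $\lesssim s$. So at that time the pullback of the final disk has size $\gtrsim\theta s^{(i)}$. These times are distinct, because at the first visit to the next level the size is $\lesssim s^{(i+1)}$. The proof of (ii) now gives $k\theta^2\lesssim1$, which is false for large $k$.

(iv) Take a visit of scale $h$. Pull back, along the same orbit, a fixed non-real disk in $V'^{-9}$. By Fact 2 we obtain a disk $U$ of size at least $y^Ch$, within distance $y^{-C}h$ of $z$. When a point of $U$ first enters $V'^{-9}$, the orbit of $z$ is still outside $V'^{-2}$. So the image of $U$ then has size between $y^Cs$ and $Cs$. Hence the first entry of each point of $U$ has scale between $y^Ch$ and $y^{-C}h$.

It follows that the disks $U$ belonging to scales differing by a factor $y^{-C}$ are disjoint. Mark each dyadic square which contains a point having a visit of scale comparable to its side. The marked subsquares of any square $Q_0$ then have total area at most $y^{-C}|Q_0|$. By the John–Nirenberg lemma, the number of marked subsquares containing a point has exponential tails. By (ii), a point has at most $Cy^{-2}$ visits of each dyadic scale. □

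We call $D(z_t,\varepsilon s)$ the *Koebe disk*. Decreasing $\varepsilon$, we assume that its pullbacks have diameter much smaller than $\eta\,d(z_l)$.

### Invariant Beltrami differentials

A Beltrami differential $\mu$ is *carried by* $W$ if $\mu=f^*\mu$ outside $W$, and $\mu=0$ at points whose orbits never meet $W$.

**Lemma 4.** *Given $\theta>0$, let $V'\subset V$ be small enough levels of large enough ratio. If $\mu$ is carried by $V'$ and $\|\mu\|_\infty\le1$, then the average of $\mu$ over any dyadic square $Q_0\subset D_j(s_j/\theta)$ of side at least $\theta s_j$ has modulus at most $\theta$.*

*Proof.* The constants $M,\Lambda,k,L,\delta,K$ will be chosen in this order. Take levels $V(0)\supset V(1)\supset\cdots$, starting from a fixed one, with successive ratios about $\Lambda$. Let $n$ be maximal with $V'\subset V(n+2K)$.

*Step 1: squares.* An *$\ell$-square* is a dyadic square $Q$ with a point $z_0\in Q$ and times $t'\le t$ such that:

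- the orbit up to time $t'$ ends in $V^9(\ell-1)$ and has radius $\varepsilon$ at that level;
- $t$ is the first time, from $t'$ on, with $z_t\in V(\ell)$, and the side of $Q$ is between $\varepsilon^2$ and $2\varepsilon^2$ times the scale of this visit;
- no point of $Q$ enters $V(n+K)$ before time $t$.

Its *type* is the index $j$ of the component containing $z_t$. By Lemma 3(i) and (iii), each point of $Q$ which enters $V'$ lies in a smaller $(\ell+1)$-square.

The third condition holds for all the squares built below, when $\ell<n$ and $K$ is large. Each new square lies in an old one, which takes care of the early times. At later times its distance to the critical set is comparable to that of an orbit avoiding $V(n+L)$.

*Step 2: bounded degree.* We claim that for some $r\in[s_j/2M,s_j/M]$, where $s=s(\ell)$, the disk $D_j(r)$ pulls back from time $t$ to time $t'$ with bounded degree, and with no critical value near its boundary. Here we pull back along the half-plane branch through a point $z'_t$ of the Koebe disk with $|\operatorname{Im}z'_t|\asymp s$.

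Keep an interval of admissible radii $r$, and follow the angle under which the real pullback of $I_j(r)$ is seen from $z'_l$. This angle starts at $\gtrsim1/M$, and does not decrease under monotone branches.

Suppose the pullback for some admissible radius reaches a critical point $c_i$. By Lemma 1(ii) and cleanness, it lies in $I_i(CM^{-\gamma}s_i)$. On the other hand $d(z'_l)\gtrsim s_i$. Shrink the interval of radii by a bounded factor, so that it stays away from its old endpoints and from the radius of the new critical value.

If the remaining pullbacks become non-real, no further critical point is met. Otherwise they either lie on one side of $v_i$, or contain $v_i$ with both sides comparable. In both cases the square root multiplies the angle by at least $cM^\gamma$. Indeed it multiplies the length of the interval by $\gtrsim M^\gamma/s_i$, while its derivative at $z'_{l+1}$ is $\lesssim1/s_i$. Angles are at most $\pi$, so for large $M$ this occurs at most $2/\gamma$ times. This proves the claim.

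By Koebe's theorem, the size of this pullback and its distance from $z_{t'}$ are controlled by the scale of the visit, up to factors $C(M)$. By Lemma 3(iii) it lies in the Koebe disk at time $t'$. So it continues univalently to time $0$. There it has size comparable to that of $Q$, and lies at a comparable distance from $Q$.

*Step 3: flat squares.* Call a dyadic square *weak* if the average of $\mu$ on it has modulus less than $\theta/3$. Call $Q$ *flat* if this average differs by at most $\delta$ from the average on each dyadic square of side $\delta\operatorname{side}Q$ within distance $\delta^{-1}\operatorname{side}Q$. By the $L^2$ square function estimate, the non-flat subsquares of $Q_0$ have total area at most $C(\delta)|Q_0|$.

If an $\ell$-square is flat and not weak, the pullback of Step 2 has degree one. Otherwise let $U$ be the earliest domain in the chain containing a critical point. Let $U'$ be the next such domain, or the final disk. Both are symmetric under $\zeta\mapsto-\zeta$, and $U\to U'$ has degree two. Let $\delta\to0$ and $K\to\infty$, rescale, and take weak limits.

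On $U$ the limit of $\mu$ is a univalent pullback of a non-zero constant. So on $U'$ it is smooth except at one point, where it behaves like a multiple of the line field of $dz^2/z$. It is also symmetric on $U'$, because $\mu=f^*\mu$. The symmetry must fix the singular point. But there it changes the sign of the field, a contradiction.

Call $(j,\ell)$ *calm* if, for every $z$ in the $j$-th component of $V^1(\ell)\setminus V(\ell+L)$, the Koebe disk at the first return of $z$ to $V(\ell-1)$ pulls back univalently to $z$. If this fails, the pullback at time one contains $v_j$ and has size at least $c(L)s_j(\ell)^2$. By cleanness, a neighborhood of $c_j$ of size between $c(L)s_j(\ell)$ and $Cs_j(\ell-1)$ is then mapped with degree two onto a component of $V^5(\ell-1)$, with critical value in $V^1(\ell-1)$.

We can append this map to a univalent chain from a higher level and repeat the preceding argument. The conclusion is that *if a flat, non-weak $\ell$-square of type $j$ exists, then $(j,\ell+2)$, $(j,\ell+3)$ and $(j,\ell+4)$ are calm.* Since the critical points are recurrent, for large $L$ no such square exists with $\ell\le7$.

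Call $\ell<n$ *free* if there is a flat, non-weak $\ell$-square of a type $j$ for which $(j,\ell)$ is not calm. There are only two types, so five consecutive levels cannot all be free. Thus the first non-free level $\ell^*\ge\ell$ satisfies $\ell^*\le\ell+4$.

*Step 4: a recursion.* Let $\pi(\ell,N)$ be the supremum, over $\ell$-squares $Q$, of the proportion of points of $Q$ which enter $V'$, lie in no weak subsquare, and lie in at most $N$ non-flat subsquares. Put $\pi(\ell,-1)=0$. For $\ell<n$ we have $\pi(\ell,N)\le\pi(\ell+1,N)$. If $\ell$ is not free, we claim that
$$\pi(\ell,N)\le\pi(\ell-6,N)+\pi(\ell+1,N-1)+\tfrac18\pi(\ell,N)+2^{-L-7}\pi(\ell+L,N).\tag{3}$$
For a non-flat square, and hence for $\ell\le7$, the second term alone suffices.

So let $Q$ be flat and not weak. Its type is calm. Points of $Q$ which lie in $V(\ell+L)$ at time $t$ are covered by $(\ell+L)$-squares. Follow every other point to its next return to $V(\ell-1)$, and then to $V(\ell)$. This places it in a smaller $\ell$-square. Keep the maximal new squares. Repeat for $k$ generations, stopping at weak or non-flat squares.

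The stopped squares give the second term of (3). The $(\ell+L)$-squares have relative area at most $Ck\max_j(s_j(\ell+L)/s_j(\ell))^2$, which gives the last term for large $L$.

For each square $Q'$ of generation at least $k/2$, pull back a fixed non-real disk in $V(\ell-7)$ by the half-plane branch of $Q'$. This gives a *hole*, whose size and distance from $Q'$ are comparable to the side of $Q'$, with constants depending on $\Lambda$. The points of the holes which enter $V'$ are covered by $(\ell-6)$-squares. This gives the first term.

A remaining point, unless it is very near $\partial Q$, has holes nearby at $k/2$ different scales. So it is near Whitney squares of the union of the holes at that many scales. These Whitney squares are disjoint. Hence the $k$-th generation squares containing remaining points have relative area at most $C(\Lambda)/k\le1/8$. This proves (3).

Now consider the maximum of $\pi(\ell,N)/2^{\ell^*-n+8N}$ over a finite range of $N$ and $\ell\le n+L$. At non-free levels $\ell<n$, (3) bounds this quotient by $5/8$ of the maximum. At a free level it is at most its value at the next level. For $\ell\ge n$ it is at most $1$. Therefore $\pi(\ell,N)\le2^{\ell+4-n+8N}$.

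By Lemma 3(iii), the points of $Q_0$ which enter $V'$ are covered by $\ell$-squares in $Q_0$, with $V(\ell)$ a bounded number of levels below $V$. The maximal weak squares contribute at most $\theta/3$ to the average. Choose $N$ so that the points in more than $N$ non-flat squares have relative area at most $\theta/3$. The remaining points contribute at most $\pi(\ell,N)$, which is small when $n-\ell$ is large. □

### Deformations

Let $W$ be $V$ or $V^2$. Let $w$ be the relative distance to $\partial W$ inside $W$, and zero outside. Let $X$ be the Banach space of differentials carried by $W$ for which
$$\|\mu\|_X=\|\mu\|_\infty+\|(\mu-f^*\mu)/w\|_\infty$$
is finite.

A *deformation off $W$* is a pair $(g,H)$, where $g$ belongs to the complexified family, $H$ is quasiconformal with coefficient $\mu\in X$, and $H\circ f=g\circ H$ outside $W$. Its *size* is $\|\mu\|_X$. For cubics we normalize by $H(z)=z+O(1/z)$. For the sine family $H$ commutes with $z\mapsto z+1$.

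**Lemma 5.** *Small deformations correspond to the small zeros of a bounded holomorphic map $\mathcal F$ from a ball in $X\times\mathbb C^2$ to $Y^2$. Its derivative in $\mu$ at the origin is $\mu\mapsto\Pi(\mu-f^*\mu)$, and this map is onto. All bounds are independent of the level.*

*Proof.* Given $\mu$, let $H$ solve the Beltrami equation. Given $\Delta\in\mathbb C^2$, modify $H$ inside $D(v_j,s_j^2/4)$ so that $v_j$ is sent to $H(v_j)+\Delta_j(H(v_j+s_j^2)-H(v_j))$. By the Bers–Royden extension theorem over Banach balls [Mi], the modified map $H^\Delta$ and its coefficient $\mu^\Delta$ can be taken holomorphic in $(\mu,\Delta)$. On each component of $W$, rescaled to the unit disk, put
$$\mathcal F(\mu,\Delta)=\mathcal B(\mu)-\mathcal B(f^*\mu^\Delta).$$
This does not depend on the choice of the modification.

The two coefficients differ by $O(w)$. Apply the formula of Fact 7 along the segment joining them, at a point at distance $\rho$ from the circle. If the dilatation is at most $K<2$, the part of the disk at distance about $2^k\rho$ contributes $O(2^{k(1-2/K)}/\rho)$. So $\mathcal F$ is bounded in $Y^2$.

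If $\mathcal F=0$, we can change $H$ inside $W$ to a map $\tilde H$ with coefficient $f^*\mu^\Delta$. Then $H^\Delta f\tilde H^{-1}$ on $H(W)$, and $HfH^{-1}$ elsewhere, fit together into a holomorphic map $g$.

In the cubic case $g$ is in the family. In the sine case $g$ induces a self-map of $\mathbb C^*$ of finite order, with two essential singularities and two critical points. So it has the form $\lambda z\exp(\lambda_1z+\lambda_2/z)$, and a translation of $H$ puts it in the family (compare [EKT]).

Conversely, in a small deformation $g$ is close to a rescaled square on the boundary of $H(W)$. Its critical values therefore determine a $\Delta=O(\|\mu\|_X)$. Lifting $H^\Delta f$ through $g$ gives $\mathcal F=0$.

For surjectivity it suffices, by iteration, to solve $\Pi(\mu-f^*\mu)=\Pi\xi$ with a bounded $\mu$ and a small error in $Y^2$, whenever $|\xi|\le w$. Note that $\Pi\xi$ is small if the average of $|\xi|/w$ is small on every Whitney square of $W$. Split $\xi$ into three parts.

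*The part where $w\le w_0$, with $w_0$ small.* Let $n(z)$ count the visits to $W$ before entering $V^{-2}$. Discard $\xi$ where $n>w^{-1/2}$. By Lemma 3(iv), this is a small part of each Whitney square. Sum the pullbacks of the rest along each orbit until it enters $V^{-2}$. The sum $\mu$ is at most $\sum_k\min(w_0,k^{-2})\lesssim\sqrt{w_0}$. It solves the equation outside $V^{-2}$, and leaves an error $O(\sqrt{w_0})$ inside.

*The part where $w>w_0$, in a very thin strip about $\mathbb R$.* This can be discarded.

*The rest, supported on a compact non-real set $Z$.* For small $\beta>0$, solve $\mu=\xi+(1-\beta1_Z)f^*\mu$ by its series. Then $\nu=\beta\mu$ satisfies $|\nu|\le1$ and $|\nu-f^*\nu|\le2\beta1_Z$. Take $V'$ as in Lemma 4, and let $\nu'$ be the differential carried by $V'$ which equals $\nu$ on $V'$. Then $|\nu-\nu'|$ is at most $2\beta$ times the number of visits to $Z$ before entering $V'$. By Lemma 3(iv), this is small in the mean when $\beta$ is small. By Lemma 4, $\nu$ has small averages on all squares of a fixed small relative size. The error $\beta1_Zf^*\mu$ equals $1_Z\nu+O(\beta)$, so it has small image under $\Pi$. □

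For a tangent vector $\tau$ to parameter space, with variation $\dot f$, and a vector field $\alpha$, put
$$\alpha^\sharp=(\alpha\circ f-\dot f)/f' .$$
Write $\alpha^{\sharp t}$ for the $t$-th iterate of this operation, and $e=\alpha^\sharp-\alpha$. Then
$$\alpha^{\sharp t}(z_0)-\alpha(z_0)=\sum_{l<t}e(z_l)/Df^l(z_0).\tag{4}$$

An element $(\mu,\Delta)$ of $\ker D\mathcal F(0)$ gives an *infinitesimal deformation* $(\tau,\alpha)$. Here $\bar\partial\alpha=\mu$ and $\dot v_j-\alpha(v_j)=\Delta_js_j^2$. The error $e$ vanishes outside $W$, and $|e|\lesssim\|\mu\|_Xs^2/d$. Let $N_V(\tau)$ be the infimum of $\|\mu\|_X$ over the infinitesimal deformations off $V$ which give $\tau$.

A *segment* is an orbit from $V^4\setminus V^{-2}$ to its first return to $V^4$. For $y\in\mathbb C^2$, let $A=\dot c_j+y_j(z-c_j)$ near $c_j$. For cubics we also allow segments which, without returning, end in a fixed neighborhood of infinity. There $A$ is the velocity of the inverse Böttcher coordinate. Put
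$$\mathfrak d(\tau,y)=\sup|A^{\sharp t}-A|/s.$$
The supremum is over all segments, and over the pullback of the inner half of the Koebe disk of each.

Suppose $e=0$ outside $V^2$, and $\alpha$ is $O(1/z)$ and holomorphic near infinity in the cubic case. By (4) and Lemma 3(i),
$$\mathfrak d(\tau,y)\lesssim\sup_{V^5}|\alpha-A|/s+\sup_{V^5\setminus V^{-3}}|e|/s.\tag{5}$$

**Lemma 6.** *(i) $N_V(\tau)+|y|\lesssim\mathfrak d(\tau,y)$.*

*(ii) Given $\theta>0$, $N_V\le\theta N_{V'}$ whenever $V'\subset V$ are small levels of large enough ratio.*

*Proof.* (i) Suppose $\mathfrak d\le1$. Let $\chi$ be a smooth cutoff, equal to $0$ on $V^{-2}$ and to $1$ outside $V^{-1}$. By Fact 2, iteration from $0$ converges to a continuous solution of $\alpha=\chi\alpha^\sharp+(1-\chi)A$. Along a segment, $b=\alpha^\sharp-A$ satisfies
$$b(z_0)=(A^{\sharp t}-A)(z_0)+\chi(z_t)b(z_t)/Df^t(z_0).$$
Lemma 3(ii) gives $|b|\lesssim s$ on the dense set of points of $V^4\setminus V^{-2}$ which enter $V^{-2}$ or escape. By continuity this holds on all of $V^4\setminus V^{-2}$.

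Now $\mu=\bar\partial\alpha=\sum_l(\chi f^*)^l(b\,\bar\partial\chi)$. Together with the $\Delta$ determined by $\alpha$, it solves the linearized equation, but it may be unbounded. Delete from $b\,\bar\partial\chi$ the points making more than $N$ visits to $V^{-1}$ before entering $V^{-2}$. The new sum has norm $O(N)$ in $X$.

By Lemma 3(iv), the change in $\mu$ has small $L^5$ averages on all disks $D(c_j,R)$ with $R\ge s_j$, uniformly as $N\to\infty$. The change in $f^*\mu$ also has small $L^5$ average on $V$, by the last statement of Lemma 3(i). Lemma 5 therefore corrects the new sum, by a small amount and with the same $\Delta$, to an infinitesimal deformation $(\tau_1,\alpha_1)$ of size $O(N)$.

By the Cauchy formula, $\alpha-\alpha_1$ is uniformly close to an affine field on each component of $V^5$. Its error, taken with respect to $\tau-\tau_1$, has no pole and is uniformly small. Moreover $\alpha-\alpha_1$ is Hölder with exponent $3/5$ and gives the velocity of $v_j$. So $(\alpha-\alpha_1)^\sharp$ gives the velocity of $c_j$ at $c_j$. By (5), $\mathfrak d(\tau-\tau_1,y')\le\frac12$ for some $y'$. Iterating gives $N_V(\tau)\lesssim1$.

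By (5) it remains to show that $|y|\lesssim\mathfrak d(0,y)$. Suppose $|y_i|=\max(|y_1|,|y_2|)=1$ and $\mathfrak d(0,y)\to0$. Take a real segment from component $i$ to component $j$. In rescaled coordinates its inverse branch is $\sqrt{k}$. By cleanness $k$ is univalent on the slit plane over the whole component. If $k'\to0$, then $\mathfrak d\gtrsim|y_i|$. Otherwise a univalent limit satisfies $y_j\zeta k'=2y_ik$. This forces $k(0)=0$ and $y_j=2y_i$, a contradiction.

(ii) Let $(\tau,\alpha)$ be an infinitesimal deformation off $V'$ of size $1$. By Lemma 4 and the Cauchy formula, $\alpha$ is within $o(s)$ of an affine field on each component of $V^5$. Also $\alpha(c_j)-\dot c_j=O(s'_j)$. Apply (5) and (i). □

### Charts

From now on $V(0)\supset V(1)\supset\cdots$ are small levels with successive ratios about $\Lambda$, a new large constant. Write $N_m=N_{V(m)}$. Let $B(\rho)$ be the ball of radius $\rho$ in $\mathbb C^2$, and $B_{\mathbb R}(\rho)$ its real part.

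**Lemma 7.** *There are $\rho>0$ and holomorphic maps $\psi_m$ from $B(\rho)$ to the complexified family, real on $B_{\mathbb R}(\rho)$, with $\psi_m(0)=f$ and $N_m(D\psi_m(0)u)\asymp|u|$, such that:*

*(i) $g=\psi_m(u)$ comes from a deformation off $V(m)$ of size $O(|u|)$, with*
$$H(c_j+z)=c_j(g)+z+O\big(|u|(|z|+s_j(m))\big)\quad\text{for small } z;$$

*(ii) every small deformation off $V^2(m)$, of size $\delta$, has $g=\psi_m(u)$ with $|u|\lesssim\delta$, and $u$ is real if the deformation is;*

*(iii) $\psi_{m+1}=\psi_m\circ\phi_m$, with $\phi_m(0)=0$ and $\|D\phi_m\|\le\frac12$;*

*(iv) the Jacobian of $\psi_m$ has no zeros, and $\psi_m$ is injective on $B_{\mathbb R}(\rho)$.*

*Proof.* Choose a real basis of the tangent space which is orthonormal up to constants for $N_m$. Lift it to bounded elements of $\ker D\mathcal F(0)$. Fact 8(i) gives a family of deformations, and we let $\psi_m(u)$ be the resulting map $g$.

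For any deformation put
$$\lambda_j=\frac{H(c_j+s_j)-H(c_j-s_j)}{2s_j},\qquad T_j(z)=c_j(g)+\lambda_j(z-c_j).$$
Each segment, from component $i$ to component $j$, gives a normalized inverse branch $T_i^{-1}g^{-t}T_j$. At infinity, use the Böttcher coordinates in place of $T_j$.

For a deformation off $V^2(m)$ of size $\delta$, we have $g^t\tilde H=Hf^t$ on the pullback of the Koebe disk. Both $H$ and $\tilde H$ are within $O(\delta s)$ of $T_j$ on $V^9(m)$. So the normalized branches are holomorphic functions of the deformation, and they move by $O(\delta s)$. Locally they depend only on $(g,\lambda)$. Their derivatives at $(f,1)$ are the quantities defining $\mathfrak d$.

Put $\Psi(u,y)=(\psi_m(u),\lambda(u)e^y)$. By Lemma 6(i), we can choose four values of normalized branches, divided by $s$, forming a map $\Phi$ for which $D(\Phi\Psi)(0)$ has a bounded inverse. As $\Phi\Psi$ is bounded and holomorphic, it is invertible on a ball of definite size.

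We claim that every small deformation satisfies $(g,\lambda)=\Psi((\Phi\Psi)^{-1}\Phi)$. Join it to the trivial deformation by Fact 8(ii). The identity holds near the center of that disk, where $\Phi$ is an injective function of $(g,\lambda)$. So it holds on the whole disk. This proves (ii).

Applying (ii) to the deformations defining $\psi_{m+1}$ gives a holomorphic $\phi_m$ with $|\phi_m(u)|\le C|u|$, where $C$ is independent of $\Lambda$. By Lemma 6(ii), $D\phi_m(0)$ is small for large $\Lambda$. Decreasing $\rho$ gives (iii).

The same comparison gives $|\log\lambda^{(m+1)}(u)-\log\lambda^{(m)}(\phi_m(u))|\lesssim|u|$. Summing with (iii), we get $\log\lambda^{(m)}(u)=O(|u|)$. Viewing the deformation at each higher level then gives (i).

Suppose $D\psi_m(u)$ kills a non-zero vector. Then $D\Psi$ kills a non-zero vector, and so does $D(\Phi\Psi)$, which is impossible.

Finally, for real $g$ an inverse branch on a half-plane is determined by the sequence of components of $g^{-1}(\mathbb C\setminus\mathbb R)$ through which it passes. This sequence is constant for real $u$. So $\Phi$ is a single-valued function of real $(g,\lambda)$. As $\lambda$ is close to $1$, the equality $\psi_m(u)=\psi_m(u')$ gives $\Phi\Psi(u,y)=\Phi\Psi(u',0)$ for a small $y$. Hence $u=u'$. □

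The set $E$ is a countable union of bounded sets on which the constants of our estimates can be taken the same. Fix one of them, $E'$. Measure means outer measure where necessary.

**Lemma 8.** *Let $f,f'\in E'$. Suppose $\psi_m(u)=\psi'_{m'}(u')$, with $m,m'$ large, $u,u'\in B_{\mathbb R}(\delta)$ and $\delta$ small. Let $s_j,s_j'$ be the radii of the two levels.*

*(i) If $s_j'\le(1+\eta/2)s_j$ for both $j$, then $f'\in\psi_m(B_{\mathbb R}(C\delta))$.*

*(ii) If $s_1'\lesssim s_1$, then $\Sigma_{f'}(s_1)\asymp\Sigma_f(s_1)$. Consequently $s_1\asymp s_1'$ if and only if $s_2\asymp s_2'$.*

*Proof.* The map $K=H'^{-1}H$ has coefficient $O(\delta)$, and conjugates $f$ to $f'$ outside $V(m)\cup K^{-1}(V'(m'))$. In case (i), Lemma 7(i) shows that this set lies in $V^1(m)$. So Lemma 7(ii) applies.

For (ii), let $r$ be a large fixed multiple of $s_1$. By symmetry assume $\Sigma_f(r)\ge\Sigma_{f'}(r)$. Take $\sigma\ge r$ nearly realizing $\Sigma_f(r)$. Take a nice interval $I\supset I_1(\sigma)$ of comparable size, and let $B=L_{c_2}(I)$. Both exceptional sets lie deep inside $I\cup B$.

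The forward images of $B$ miss $B$ until they enter $I$. So $K$ is a conjugacy along the orbit of an outer part of $B$. By Lemma 7(i), and Lemma 1(ii) for $f'$, we get $\varphi_{f'}(C\sigma)\gtrsim\varphi_f(\sigma)$. Thus $\Sigma_{f'}(r)\gtrsim\Sigma_f(r)$. If $\sigma\asymp\sigma_0$, this holds simply because $\Sigma_f(r)\lesssim r^{1/\gamma}$. Now use (1). □

### Almost parabolic orbits

Put
$$\mathcal D_m=2+\sup_{B(\rho/2)}\big|\nabla\log|\operatorname{Jac}\psi_m|\big| .$$
Let $r_m(t)\le\frac12$ be the largest radius shared by all real orbits of length at most $t$ which avoid $V(m+2)$ and end in $V^9(m)$. Let $r_m=\inf_t r_m(t)$.

Complex orbits which avoid $V^{-9}(m+1)$ and end in $V^8(m)$ have radius $cr_m$. To see this, repeat the proof of Lemma 3(i), with $J_t$ of radius a small multiple of $r_ms$. The pullbacks $J_l$ are short compared with their distance to the critical set. None contains the image of a real component of $V^{-10}(m+1)$, because the orbit of an endpoint of that component would then contradict the definition of $r_m$.

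Apply (4) to a deformation off $V(m)$, along a segment of level $m+1$. Lemmas 3(ii) and 6(i) give $N_{m+1}\lesssim r_m^{-3}N_m$. So $|\operatorname{Jac}\phi_m(0)|\gtrsim r_m^6$. The function $-\log|\operatorname{Jac}\phi_m|$ is positive and pluriharmonic. Harnack's inequality and Lemma 7(iii) therefore give
$$\mathcal D_{m+1}\le\tfrac12\mathcal D_m+C\log(1/r_m).\tag{6}$$

**Definition 2.** The level $m$ is *almost parabolic* if there is a real orbit $x_0,\dots,x_q$, with $q\ge1$, avoiding $V(m+2)$, such that $x_0\in V^{-9}(m)$ and
$$|x_q-x_0|\le\kappa s,\qquad|Df^q(x_0)|\le1+\kappa,\qquad\text{where }\kappa=(r_m(q)/\mathcal D_m)^{K}.$$
The large constant $K$ is fixed in Lemma 10.

**Lemma 9.** *If $m$ is not almost parabolic, then $r_m\ge\mathcal D_m^{-C}$.*

*Proof.* At each critical point we define nested nice intervals $A_0\supset A_1\supset\cdots$. Let $A_0$ contain the real trace of that component of $V(m)$, and have comparable size. Given $A_i$, take its principal nest $(I_k)$. Let $R=f^q$ be the first return of the critical point to $A_i$. Let $A_{i+1}$ be the first $I_n$ which misses $R(c)$.

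If there is no such $n$, let $A_{i+1}$ be the interior of the limiting restrictive interval. In that case let $A_{i+2}$ be the symmetric interval bounded by the fixed point of Fact 4.

By Facts 3(i) and 4, we are inside $V(m+2)$ after boundedly many steps. Call $A_i\setminus A_{i+1}$ a *block*, and call the return time of the critical point to $A_i$ its *period*.

Fix $t$, and an orbit as in the definition of $r_m(t)$. Let $q_*$ be the largest block period not exceeding $t/2$, or $0$ if there is none. Put $\omega=(r_m(q_*)/\mathcal D_m)^{K'}$, with $K'\gg K$. Pull back the interval of radius $\eta s$ about the last point. Whenever the pullback $B$ contains a critical point, call it a *hit*, and cut it down to its part within $\omega s$ of the orbit before continuing. By cleanness, every hit lies in $V^{-10}(m)$. Assign it to the block for which $B\subset A_i$ and $B\not\subset A_{i+1}$.

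We claim that no block receives four hits. Suppose $B_1,\dots,B_4$ are such hits, listed backwards in time, in a block coming from a principal nest. Each maps into the preceding one, so their depths in the nest strictly increase. Hence $B_3$ contains the endpoints of some $I_k$ and $I_{k+1}$ with $k+1\le n$.

The endpoints of $I_k$ visit $A_i$ only at the times $q,2q,\dots,(k-1)q$. So the iterate taking $B_3$ into $B_1$ is $R^j$, with $2\le j<k$. In particular $q\le q_*$. The intervals $T_l=R^l(B_3)$ and $T_{l+1}$ each contain an endpoint of $I_{k-l}$. Thus they meet, up to symmetry. In a block inside a restrictive interval the same conclusions hold, since every $T_l$ contains the fixed point.

We have $|T_0|\gtrsim s$ and $|T_j|\le2\omega s$. Take the first $l$ with $|T_{l+1}|\le2\omega s$. The piece of the orbit from $T_l$ to $T_{l+1}$ has radius $r_m(q)\gg\omega$. By Koebe's theorem, its derivative is at most $1+C\omega/r_m(q)$, and $|T_l|\lesssim\omega s/r_m(q)$. Replacing its first point by the symmetric one if necessary, we find that $m$ is almost parabolic. This proves the claim.

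So the number of hits is bounded. Follow a short interval about the orbit, and measure it in the hyperbolic metric of the interval being pulled back. Monotone pullbacks do not increase its length. At a hit, the orbit is at distance $\gtrsim|B|$ from the critical point. So the fold multiplies the length by at most $C$, and the cut by at most $C/\omega$.

An interval of radius $(\omega/C)^Cs$ therefore never reaches a critical point. This gives $r_m(t)\ge(r_m(q_*)/\mathcal D_m)^C$. There are boundedly many block periods, so boundedly many applications of this inequality finish the proof. □

**Lemma 10.** *If $K$ is large and $m$ is almost parabolic, then for at least a third of the points $u\in B_{\mathbb R}(\sqrt\kappa)$, the map $\psi_m(u)$ has a non-repelling cycle whose distance from one of its critical points $c_j$ is $\asymp s_j(m)$.*

*Proof.* Put $S=1/r_m(q)$ and rescale so that $s=1$. By Lemma 3(ii), the orbit visits $V^4(m)$ at most $S^C$ times, and all derivatives between visits lie between $S^{-C}$ and $S^C$. The maps between visits are univalent on disks of radius $S^{-C}$. Their Schwarzian derivatives are at most $-c$, because of the first step.

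Suppose such a map moves a point by at most $\omega$, where $\omega\le S^{-C}$, and has derivative $\lambda$ there. All real cycles of $f$ repel, so $|\lambda|\ge1-S^C\sqrt\omega$. If $\lambda<0$, then in fact $|\lambda|\ge1+S^{-C}$. Otherwise the second iterate would have an almost neutral fixed point with small second derivative and definitely negative third derivative. It would then have a non-repelling fixed point nearby.

It follows that $Df^q(x_0)=1+O(S^C\sqrt\kappa)$. It also follows that, for a suitable $\omega=S^{-C}$, we have $Df^l(x_0)>0$ whenever $x_l$ is within $2\omega$ of $x_0$.

Take a smooth field $e_0$ supported in $D(x_0,2\omega)$, with bounded gradient, non-negative on $\mathbb R$, and with $e_0(x_0)=\omega$. Then
$$\sum_{l<q}e_0(x_l)/Df^l(x_0)\ge\omega .$$
Given $y>0$, delete from $\bar\partial e_0$ the points with $|\operatorname{Im}z|<y$. Delete also those which visit the rest of its support more than $y^{-C}$ times before entering $V^{-2}(m+3)$. By Lemma 3(iv), the deleted area is $O(y)$.

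Sum the pullbacks of what remains until the entry to $V^{-2}(m+3)$. Correct the resulting error on that set by Lemma 5 at level $m+3$. Correct for the deleted part by Lemma 5 at level $m$. We obtain an infinitesimal deformation $(\tau,\alpha)$ off $V(m)$, of size at most $y^{-C}$, with $e=e_0+O(\sqrt y)$ outside $V(m+3)$. For a suitable $y=S^{-C}$, the sum in (4) along our orbit has modulus at least $\omega/2$.

Let $R_u$ be the $q$-th iterate of $\psi_m(u)$ near $x_0$, normalized by $T_j$. Its inverse is a composition of at most $S^C$ normalized return branches. Each of these moves by $O(|u|)$, as in Lemma 7. So $R_u(x)$ is holomorphic and bounded for $|u|,|x-x_0|\le S^{-C}$.

The derivative of $R_u(x_0)$ in the direction $\tau$ is $-Df^q(x_0)(A^{\sharp q}-A)(x_0)$. The last factor differs from the sum in (4) by
$$(\alpha-A)(x_0)-(\alpha-A)(x_q)/Df^q(x_0)=O(S^C\sqrt\kappa).$$
Hence $R_u(x_0)-x_0$ has gradient at least $S^{-C}$ at $u=0$. For $K$ large, it takes each sign on at least a third of $B_{\mathbb R}(\sqrt\kappa)$.

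By the bound on the Schwarzian, either $|R_0''(x_0)|\ge c$ or $R_0'''(x_0)\le-c$. So, at distance $S^{-C}$ from $x_0$, either $R_0(x)-x\ge S^{-C}$ on the left or $R_0(x)-x\le-S^{-C}$ on the right. This persists on $B_{\mathbb R}(\sqrt\kappa)$. For one of the two signs, $R_u(x)-x$ therefore changes from positive to negative. This gives a non-repelling cycle shadowing $x_0,\dots,x_q$. □

**Lemma 11.** *For almost every $f\in E'$, the sequences $\mathcal D_m$ and $1/r_m$ are bounded.*

*Proof.* Sort the pairs $(f,m)$ with $m$ large and almost parabolic into classes, according to the integer parts of $(4/\eta)\log s_j(m)$, $j=1,2$. For a class $\mathcal K$, let $E_{\mathcal K}$ be the set of maps $f$ occurring in it. Let $Z_{\mathcal K}$ be the union of the sets of maps with non-repelling cycles given by Lemma 10.

Among the sets $\psi_m(B_{\mathbb R}(\sqrt\kappa))$ of the class, choose a disjoint family such that every set meets a chosen one of at least half its radius. By Lemma 8(i), the $C$-fold enlargements of the chosen sets cover $E_{\mathcal K}$. Since $\sqrt\kappa\,\mathcal D_m\le1$, the Jacobians have bounded distortion on these enlargements. Hence $|E_{\mathcal K}|\lesssim|Z_{\mathcal K}|$.

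A map $g$ lies in boundedly many of the sets $Z_{\mathcal K}$. Indeed it has at most two non-repelling cycles. A cycle and an index $j$ determine $s_j$ up to a bounded factor, and Lemma 8(ii) then determines the other radius. Thus $\sum|E_{\mathcal K}|<\infty$.

By the Borel–Cantelli lemma, almost every $f$ has only finitely many almost parabolic levels. For such $f$, (6) and Lemma 9 give $\mathcal D_{m+1}\le\frac12\mathcal D_m+C\log\mathcal D_m$ for large $m$. So $\mathcal D_m$ is bounded, and then so is $1/r_m$. □

### Proof of Theorems 1 and 2

Suppose first that a solenoid contains only one critical point. A deep return map is then unimodal, and it persists on a disk of parameters. Countably many such disks cover these parameters. In each disk choose a hyperbolic parameter, and apply Fact 6 on every line through it. In polar coordinates, the parameters with an infinitely renormalizable return map have measure zero.

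It remains to show that $|E|=0$. Otherwise, by Lemma 11, some $E'$ has a subset $E''$ of positive measure on which $\mathcal D_m$ and $1/r_m$ are uniformly bounded.

*Step 1: a density point.* Fix a small $\rho_1$. We claim that for almost every $f\in E''$, the sets $\psi_m^{-1}(E'')$ become dense in $B_{\mathbb R}(\rho_1)$ as $m\to\infty$.

Consider those $f$ for which, infinitely often, a ball of radius $\delta$ is missed. Let $O$ be any open set containing $\overline{E''}$. For each such $f$ choose such an $m$ with $\psi_m(B_{\mathbb R}(\rho_1))\subset O$. Select a disjoint family of these sets, giving preference to large $s_1(m)$. By Lemma 8, the corresponding sets $\psi_{m-C}(B_{\mathbb R}(C\rho_1))$ cover all the maps considered. Jacobians have bounded distortion, and bounded ratios between consecutive levels. So these maps have measure at most $C\delta^{-2}|O\setminus\overline{E''}|$, which is arbitrarily small. Fix an $f$ satisfying the claim.

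*Step 2: a limit family.* Take restrictive pairs $J_1^n,J_2^n$ of $f$, with periods tending to infinity. Choose $m_n$ so that $s_j(m_n)$ is comparable to $|J_j^n|$, but smaller by a large factor. On fixed complex neighborhoods of these intervals, the transition maps avoid $V(m_n)$ at intermediate times, by Koebe's theorem.

By Fact 4 and Lemma 7, along a subsequence the rescaled transition maps of $\psi_{m_n}(u)$ converge to a holomorphic family $G_u=(G_{1,u},G_{2,u})$ near $J_1\sqcup J_2$. We normalize so that its critical points do not move.

By Step 1, each $G_u$ with $u$ small and real is a limit of rescaled transition maps of members of $E''$. This has two consequences.

(a) *All real cycles of $G_u$ repel.* An attracting cycle would persist. A neutral cycle would be followed for an arbitrarily long time by orbits of members of $E''$. At the deepest level which they visit, these orbits expand at a uniform exponential rate, by Lemma 3(ii) and the bound on $1/r_m$.

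(b) *$G_u$ has no trap*, that is, no finite union of closed intervals which is mapped into its interior and contains exactly one critical point. A trap would persist, but for maps in $E$ each critical orbit accumulates on both critical points.

We also need the following.

(c) *Critical values of $G_0$ which land on repelling cycles, without meeting a critical point, can be moved off their preperiodic positions independently, with non-zero derivative in $u$.* Choose a fixed $k$ such that $V(m_n+k)$ misses these orbits. By Lemma 5 there are infinitesimal deformations off this level with any prescribed $\Delta$. Their norms $N_{m_n}$ are bounded. In the limit $\alpha^\sharp=\alpha$ along the orbits, so $\alpha$ gives the velocity of the preperiodic points. The velocity of the critical value differs from it by a non-zero multiple of $\Delta_j$.

Call a real $u$ *generic* if every coincidence between points of the critical orbits which holds at $u$ holds identically. Generic points are dense. At a generic point both critical orbits are infinite. Otherwise some critical orbit would be finite for all $u$, and we could apply (c) to the last critical point on it at $u=0$.

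*Step 3: the kneading data are constant.* Let $\Omega$ be a connected open set of small real $u$ on which $G_u$ preserves the continuations of $J_1,J_2$, with critical values in their interiors.

Let $u\in\Omega$ be generic. By (a) and the absence of wandering intervals, $G_u$ has a solenoid or a transitive cycle of intervals containing a critical point [MS]. This set contains both critical points. Otherwise a deep cycle about the solenoid, or a slight enlargement of the transitive cycle, would give a trap; in the second case we use that the critical orbit is infinite. So both critical points are limits of periodic points.

By (a), all periodic points persist throughout $\Omega$, with constant itineraries. Their itineraries bound the one-sided itineraries of the critical values, and at a generic point these bounds are attained in the limit. Hence all generic points of $\Omega$ have the same kneading data, and the maps are topologically conjugate.

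Suppose a critical value of $G_0$ were an endpoint of $J_1$ or $J_2$. By (c) we could take for $\Omega$ a small open sector with vertex $0$. As $u\to0$ in $\Omega$, that critical orbit spends an unbounded time near the periodic endpoints, so its itinerary is not constant. Therefore both critical values of $G_0$ are interior, and we may take $\Omega$ to be a ball about $0$.

*Step 4: a conjugating vector field.* For generic $u$, the map $F_u=G_{2,u}\circ G_{1,u}$ is polynomial-like of degree four. Its critical points are real, since otherwise $G_u$ would have a trap. By straightening [DH] and Fact 5, any two of these maps are hybrid equivalent.

Choose a real-symmetric map between fundamental annuli of $F_u$ and $F_{u'}$, with coefficient $O(|u-u'|)$, which conjugates on the boundary and is the identity on the outer curve. Lift it to the complement of the filled Julia set. It preserves the real access to the fixed endpoint. So it glues with the hybrid equivalence [DH, Chapter I], giving a conjugacy $h$ with coefficient $O(|u-u'|)$.

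Let $u,u'\to0$, with $(u'-u)/|u'-u|$ tending to a unit vector $u_*$. A limit of $(h-\mathrm{id})/|u'-u|$ is a vector field $\beta$ near $J_1$, with bounded $\bar\partial\beta$. Lift it through $G_2$ to a neighborhood of $J_2$. Then $\beta$ vanishes at the critical points and satisfies $\beta^\sharp=\beta$ for both transition maps, with respect to the variation in the direction $u_*$.

Put $\tau_n=D\psi_{m_n}(0)u_*$. By Lemma 7(iii),
$$N_{m_n+k}(\tau_n)\gtrsim2^k.\tag{7}$$

*Step 5: the contradiction.* We show that $\limsup_nN_{m_n+k}(\tau_n)$ is bounded independently of $k$.

Choose intervals slightly smaller than $J_1,J_2$ whose union $G_0$ maps into its interior. Let $\mathcal U$ be a pair of thin rectangles over them. A $G_0$-orbit can leave $\mathcal U$ only by moving to a point at a definite distance from $\mathbb R$. Fix $k_0$ so that $V'=V(m_n+k_0)$ lies in the rescaled $\mathcal U$.

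Since $1/r_m$ is bounded, $\tau_n$ comes from an infinitesimal deformation $\alpha$ off $V'$ of bounded size. Transfer $\beta$ to the coordinates of $f$, adding the velocity of the normalization. Then $|\alpha-\beta|\lesssim s'$ near $\mathcal U$. The equation for $\beta$ holds for the transition maps of $f$ up to an error $o(s')$ as $n\to\infty$.

Let $V''=V(m_n+k)$, with $k>k_0$. As $\bar\partial\beta$ is bounded, there is an affine field $A$ with $A(c_j)=\dot c_j$ and $|\beta-A|\lesssim s''$ on $V''^5$. Compute $A^{\sharp t}-A$ along a segment of level $V''$ as follows. Use $\beta$ until the orbit leaves $\mathcal U$. Then use $\alpha$ until it next enters $V'$. Then use $\beta$ again, and so on.

As in (4), each change of field costs at most a constant times the scale of that visit. The exits are at a definite distance from $\mathbb R$, so they have definite radius. The first exit therefore has scale $\lesssim d(z_0)\lesssim s''$. By Lemma 3(ii), the scales of all the exits sum to $O(s'')$. By Lemma 3(i), the scale of each entry is at most a constant times that of the preceding exit. The two ends of the segment also cost $O(s'')$. None of these constants depends on $k$.

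The errors in the equation for $\beta$ cost $o(1)$ times the sum of the scales of all visits to $\mathcal U$. This sum is at most $C(k)s''$. To see this, apply Lemma 3(ii) successively at the levels from $V''$ up to one containing $\mathcal U$, using the bound on $1/r_m$ at each.

Thus $\mathfrak d(\tau_n,y)\le C+o(1)$ at the level $V''$. By Lemma 6(i), $N_{m_n+k}(\tau_n)\lesssim1$ for large $n$, which contradicts (7) when $k$ is large. So $|E|=0$. □
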